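\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}

\begin{document}

\title[A singular thin free boundary]{A singular minimizer of the thin one-phase problem in dimension seven}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a minimizing cone for the thin one-phase problem in $\R^{7+1}$ whose free boundary is singular at the origin. Seven is the dimension in which singularities are conjectured to appear first. As a corollary, for every $n\ge7$ there are minimizers in $\R^{n+1}$ with a singular set of dimension $n-7$.
\end{abstract}
\maketitle

\section{Introduction}

The thin one-phase problem, introduced by Caffarelli, Roquejoffre and Sire \cite{CRS}, concerns the local minimizers $u\ge0$ of
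$$E(u,\Omega)=\int_\Omega|\nabla u|^2\,dX+\mathcal H^n\big(\{u>0\}\cap\{y=0\}\cap\Omega\big),\qquad X=(x,y)\in\R^n\times\R,$$
which are even in $y$. The free boundary $F(u)$ is the boundary in $\R^n$ of the set $\{u(\cdot,0)>0\}$. A {\it minimizing cone} is a global minimizer which is homogeneous of degree $1/2$. Let $n^*\le\infty$ be the first $n$ for which some minimizing cone in $\R^{n+1}$ has a non-flat free boundary. The regularity theory of \cite{DR,DS1,DS2} (see also \cite{EKPSS}) can be summarized as follows.

\begin{thm}\label{known}
We have $n^*\ge3$, and the free boundary of a minimizer in $\R^{n+1}$ is $C^\infty$ outside a closed set of Hausdorff dimension at most $n-n^*$.
\end{thm}

The smoothness comes from the Schauder theory in slit domains of De Silva and Savin \cite{DS2}, which they extended and applied to the Signorini problem in \cite{DS3}. That theory gives no information on whether the exceptional set in Theorem \ref{known} can be nonempty. Fern\'andez-Real and Ros-Oton \cite{FR} asked for the value of $n^*$. They showed that axially symmetric stable cones are flat for $n\le5$, and conjectured that all stable cones are flat for $n\le6$. To our knowledge, the literature contains no singular minimizer in any dimension.

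In this paper we find one in the first dimension that the conjecture allows.

\begin{thm}\label{main}
There is a minimizing cone $U$ in $\R^{7+1}$ with
$$F(U)=\big\{(x',x'')\in\R^4\times\R^3:\ |x''|^2=c\,|x|^2\big\}$$
for some $c\in[0.5285,\,0.53]$. In particular $n^*\le7$.
\end{thm}

A minimizer remains one when variables are added on which it does not depend \cite[Section 3]{DS1}. This gives the following.

\begin{cor}
For every $n\ge7$ there is a minimizer in $\R^{n+1}$ whose free boundary has the singular set $\{0\}\times\R^{n-7}$.
\end{cor}

Thus the conjecture of \cite{FR} cannot be extended to $n=7$, and if it is true then $n^*=7$. We do not address the dimensions $3\le n\le6$.

\medskip

{\bf The classical one-phase problem.} Theorem \ref{main} is the thin counterpart of the theorem of De Silva and Jerison \cite{DJ}, who found a singular minimizer of the Alt--Caffarelli functional in $\R^7$. Minimizing cones for that functional are flat in dimensions three \cite{CJK} and four \cite{JS}, and up to dimension six by the recent preprint \cite{O}. Classical cones with two rotational symmetries were introduced by Hong \cite{Ho}, and their stability and minimality were studied by Firester, Tsiamis and Wang \cite{FTW1,FTW2}. Minimality is proved in \cite{DJ,FTW2} by trapping the cone between barriers. In the thin problem the gradient blows up on the free boundary and the equation on $\{y=0\}$ is nonlocal, and we argue with the energy instead.

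Our proof has two main ingredients. The first is an exact factorization. For functions with $O(4)\times O(3)$ symmetry, the angular part of the sharp Hardy inequality for $(-\Delta)^{1/2}$ in $\R^7$ is the squared norm of an Abel transform, which respects the supports of the competitors. After this transform the energy on each sphere is local. It can be minimized explicitly for each position of the free boundary.

On some spheres this minimum is lower than the energy of the cone. The second ingredient shows that the gain is paid for by the remainder in Hardy's inequality. We keep one scalar component of the remainder and calibrate the resulting problem in one variable.

Hardy's inequality was used to prove minimality of a homogeneous solution by J\"ager and Kaul \cite{JK}. Abel transforms are a classical tool for mixed boundary value problems \cite{S}. Our differential inequality is in the spirit of Lawlor's criterion for area-minimizing cones \cite{L}.

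There is little room in dimension seven, so we have to follow the constants. The numerical input consists of two continued fractions and of values of explicit elementary functions and integrals. The values that we need are listed.

The sections are arranged as follows. Section 2 contains the notation and the properties of the cone. In Section 3 we reduce its minimality to a differential inequality. We solve this inequality for competitors below the cone in Section 4, and for competitors above it in Section 5. The construction of the cone and the proofs of three lemmas are left to Section 6.

\section{Notation and statement of main results}

\subsection{Notation}
From now on $n=7$, $x=(x',x'')\in\R^4\times\R^3$ and $r=|X|$. Unspecified positive constants are denoted by $M$. An $O(4)\times O(3)$ invariant function on the unit sphere of $\R^7$ is a function of
$$q=|x''|^2/|x|^2\in[0,1].$$
On $(0,1)$ we use the measures
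$$dm=q^{1/2}(1-q)\,dq,\qquad d\mu=q(1-q)^{1/2}\,dq,$$
so that
$$dm=\omega\,d\mu,\qquad \omega=\Big(\frac{1-q}{q}\Big)^{1/2}.$$
The surface measure of the sphere corresponds to $\kappa\, m$ for a constant $\kappa>0$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the product and the norm of $L^2(\mu)$. The first orthogonal polynomials for $\mu$ are
$$\pi_0=1,\quad \pi_1=1-\tfrac74q,\quad \pi_2=1-\tfrac92q+\tfrac{33}8q^2,\quad \pi_3=1-\tfrac{33}4q+\tfrac{143}8q^2-\tfrac{715}{64}q^3,$$
with $\|\pi_j\|^2=\frac4{15},\frac2{45},\frac4{273},\frac1{153}$ respectively.

We define the Abel transform $T:L^2(\mu)\to L^2(m)$ and its adjoint by
\begin{align*}
Tf(q)&=\frac1{\sqrt\pi\,(1-q)}\int_q^1\frac{(1-p)^{1/2}f(p)}{(p-q)^{1/2}}\,dp,\\
T^*f(q)&=\frac1{\sqrt\pi\,q}\int_0^q\frac{p^{1/2}f(p)}{(q-p)^{1/2}}\,dp.
\end{align*}

\begin{lem}\label{abel}
$T$ maps the $j$-th orthonormal polynomial for $\mu$ to $s_j$ times the $j$-th orthonormal polynomial for $m$, where $s_j=\Gamma(j+\frac32)/\Gamma(j+2)$. If $Tf=0$ on $(\theta,1)$, then $f=0$ on $(\theta,1)$.
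\end{lem}

\begin{proof}
We have $T(1-q)^j=s_j(1-q)^j$ and $T^*q^j=s_jq^j$. So $T$ and $T^*$ preserve degrees and multiply leading coefficients by $s_j$. As they are adjoint, they map orthogonal polynomials to orthogonal polynomials, and $T^*T$ has eigenvalues $s_j^2$. The last statement is the uniqueness for Abel's equation.
\end{proof}

\subsection{Main results}
We first describe the cone. Define
\begin{align*}
Q_0(\zeta)&=1+1.0015\,\zeta-0.145\,\zeta^2+0.065\,\zeta^3-0.04\,\zeta^4,\\
\bar g(q)&=\begin{cases}\dfrac{0.6652}{\sqrt{1-q}}\,Q_0\Big(\dfrac{0.53-q}{0.47}\Big),&0\le q\le0.5285,\\[2mm] 0.4273+0.2879/q,&0.53\le q\le1.\end{cases}
\end{align*}

\begin{prop}\label{cone}
There exist $c\in[0.5285,0.53]$ and a continuous function $U\ge0$ in $H^1_{loc}(\R^8)$, homogeneous of degree $1/2$, even in $y$ and $O(4)\times O(3)$ invariant, with the following properties.

\textup{(i)} The zero set of $U$ is the slit $\mathcal P=\{y=0,\ |x''|^2\ge c|x|^2\}$. Outside $\mathcal P$ the function $U$ is harmonic, and $|\nabla U|\le M\operatorname{dist}(X,F(U))^{-1/2}$.

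\textup{(ii)} $U$ is nondecreasing in $|x'|$, nonincreasing in $|x''|$, and $U\ge M^{-1}|y|r^{-1/2}$. Moreover $U\to\infty$ as $|x'|\to\infty$, and $U/|y|\to0$ as $|x''|\to\infty$, locally uniformly in the other variables.

\textup{(iii)} Let $U(q)$ and $\sigma(q)$ be the values of $U$ and $\p_yU(\cdot,0^+)$ on the unit sphere of $\R^7$. There is a bounded function $g\ge1/2$ on $(0,1)$ such that
$$2U=T(g\chi_{(0,c)}),\qquad T^*\sigma=g\chi_{(c,1)}.$$
With $\xi=|q-c|$ it satisfies
\begin{align}
g&\ge\bar g\ \text{ on }(0,0.5285],& g&\ge(1+0.06\xi-1.7\xi^2)\sqrt\omega\ \text{ on }[0.48,c),\label{low}\\
g&\le\bar g\ \text{ on }[0.53,1),& g&\le(1-0.06\xi+1.6\xi^2)\sqrt\omega\ \text{ on }(c,0.58].\label{up}
\end{align}
\end{prop}

The free boundary condition is contained in the fact that $g^2=\omega$ at $q=c$. Our main result, which implies Theorem \ref{main}, is the following.

\begin{thm}\label{min}
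The function $U$ of Proposition \ref{cone} minimizes $E$ in every ball.
\end{thm}

\section{Reduction to one variable}

If $u-U\in H^1(\R^8)$ has compact support, we set $\mathcal E(u)=E(u,B_R)-E(U,B_R)$ for $R$ large. We call such a function $u\ge0$ a {\it monotone competitor} if it is even in $y$, and its trace on $\{y=0\}$ is a function of $|x'|$ and $|x''|$, nondecreasing in the first and nonincreasing in the second. The next two lemmas are proved in Section \ref{tech}.

\begin{lem}\label{sym}
If Theorem \ref{min} fails, there is a monotone competitor $u$ with $\mathcal E(u)<0$ such that $u\le U$ or $u\ge U$.
\end{lem}

We use the diagonalization of $(-\Delta)^{1/2}$ by the Mellin transform \cite{He,Y}. Let $\phi\in H^{1/2}(\R^7)$, and write $\phi=|x|^{-3}\sum\phi_\ell(\log|x|)Y_\ell$, with $Y_\ell$ orthonormal spherical harmonics of degree $\ell$. Then, with the unitary Fourier transform,
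\begin{equation}\label{mellin}
\int_{\R^7}|(-\Delta)^{1/4}\phi|^2\,dx=\sum_\ell\int_\R2\left|\frac{\Gamma(\frac{\ell+4+i\tau}2)}{\Gamma(\frac{\ell+3+i\tau}2)}\right|^2|\hat\phi_\ell(\tau)|^2\,d\tau .
\end{equation}
The invariant harmonics are the orthogonal polynomials for $m$, with $\ell=2j$. By the product formula for $\Gamma$, the corresponding multiplier is $2s_j^{-2}(1+R_j(\tau^2))$, where
\begin{equation}\label{R}
1+R_j(s)=\prod_{l\ge j}\frac{1+s/(2l+3)^2}{1+s/(2l+4)^2},\qquad R_j(s)>0\ \text{ for }s>0.
\end{equation}
The numbers $s_j$ are those of Lemma \ref{abel}. This is the factorization mentioned in the introduction.

\begin{lem}\label{symbol}
For $s>0$ and $0\le j\le3$ we have $s/R_j(s)\le A_j+B_js$, where
$$(A_j)=(14.76,\ 42.7,\ 86.5,\ 146.4),\qquad(B_j)=(0.2573,\ 0.3612,\ 0.415,\ 0.445).$$
\end{lem}

\begin{defn}
A polynomial $k=\sum_{j\le3}k_j\pi_j$ and a number $C_0$ form an {\it admissible pair} if
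$$\sum A_jk_j^2\|\pi_j\|^2\le\frac{49}4,\qquad\sum B_jk_j^2\|\pi_j\|^2\le C_0.$$
\end{defn}

Given such a pair and $\theta\in[0,1]$, let $I_\theta$ be the interval with endpoints $\theta$ and $c$, and set
$$D(\theta)=\int_c^\theta(g^2-\omega)\,d\mu,\qquad Z(\theta)=\int_{I_\theta}gk\,d\mu,\qquad C(\theta)=C_0+\int_0^\theta k^2\,d\mu,$$
$$W(\theta,z)=D(\theta)-\frac{(z-Z(\theta))^2}{C(\theta)}.$$
The integral in $D$ is oriented. We will see that $D(\theta)$ is the most energy that can be gained on one sphere by moving the free boundary from $c$ to $\theta$.

\begin{prop}\label{crit}
Let $I=[0,c]$, respectively $I=[c,1]$. Assume that there are an admissible pair and a continuous, piecewise polynomial function $\eta$ on $\R$, with $|\eta|+|z\eta'|\le Mz^2$, such that
\begin{equation}\label{HJ}
W(\theta,z)\le J(z):=\eta-\frac12z\eta'-\frac1{16}(\eta')^2\qquad\text{for all }\theta\in I,\ z\in\R.
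\end{equation}
(At a corner of $\eta$ either one-sided derivative may be used.) Then $\mathcal E(u)\ge0$ for every monotone competitor $u\le U$, respectively $u\ge U$.
\end{prop}

\begin{proof}
{\it Step 1.} Let $\phi=u-U$. We integrate by parts, which is justified by Proposition \ref{cone}(i): we first take $\phi$ smooth and cut off near $F(U)$, and then we use that $\p_yU(\cdot,0^+)\in L^{7/4}_{loc}$ while traces of $H^1$ functions are in $L^{7/3}$. This gives
$$\frac12\mathcal E(u)=\int_{y>0}|\nabla\phi|^2\,dX-2\int_{\R^7}\phi\,\p_yU\,dx+\frac12\int_{\R^7}(\chi_{\{u>0\}}-\chi_{\{U>0\}})\,dx.$$
The first term is at least the left side of \eqref{mellin} for the trace of $\phi$. Write
$$\phi(x,0)=|x|^{1/2}\psi(t,q),\qquad t=\log|x|.$$
By \eqref{mellin} and Lemma \ref{abel} we have $2\psi(t,\cdot)=T\gamma(t,\cdot)$, where $\Phi:=e^{7t/2}\gamma$ belongs to $L^2(dt\,d\mu)$. Let $\Phi_j(t)$ be the coefficients of $\Phi$ in the orthonormal polynomials for $\mu$.

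On each sphere the trace of $u$ is nonincreasing in $q$. So its positivity set is an interval $(0,\theta(t))$, and $\theta(t)\in I$. Since $2\int\psi\sigma\,dm=\langle\gamma,T^*\sigma\rangle$, we obtain
\begin{equation}\label{E1}
\frac{\mathcal E(u)}\kappa\ge\sum_j\int_\R R_j(\tau^2)|\hat\Phi_j|^2\,d\tau+\int_\R e^{7t}\Big[\|\gamma\|^2-2\int_c^1\gamma g\,d\mu+\int_c^{\theta}\omega\,d\mu\Big]dt.
\end{equation}
The function $T(g\chi_{(0,c)}+\gamma)=2(U+\psi)$ vanishes on $(\theta,1)$. By Lemma \ref{abel},
$$\gamma=\mp g\chi_{I_\theta}+h,\qquad h=0\ \text{ on }(\theta,1),$$
with the upper sign if $I=[0,c]$. In both cases the bracket in \eqref{E1} equals $\|h\|^2-D(\theta)$.

\smallskip

{\it Step 2.} Let
$$v(t)=\mp\langle\gamma,k\rangle=Z(\theta)\mp\langle h,k\rangle,\qquad V=e^{7t/2}v\in L^2(\R).$$
The Cauchy--Schwarz inequality, Lemma \ref{symbol} and admissibility give
$$|\hat V|^2\le\Big(C_0+\frac{49}{4\tau^2}\Big)\sum_jR_j(\tau^2)|\hat\Phi_j|^2.$$
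Define $w\in H^2(\R)$ by $\hat w=\hat V/(1+\frac4{49}C_0\tau^2)$, and let $z(t)=e^{-7t/2}w(t)$. Then
$$\frac{|\hat V|^2}{C_0+49/(4\tau^2)}=\frac{|\hat V-\hat w|^2}{C_0}+\frac4{49}\tau^2|\hat w|^2.$$
Hence the first term in \eqref{E1} is at least
$$\int_\R e^{7t}\Big[\frac{(v-z)^2}{C_0}+\Big(z+\frac27z'\Big)^2\Big]dt.$$
As $h$ is supported in $[0,\theta]$, the Cauchy--Schwarz inequality also gives
$$\|h\|^2+\frac{(v-z)^2}{C_0}\ge\frac{(z-Z(\theta))^2}{C(\theta)}.$$
Therefore
\begin{equation}\label{E2}
\frac{\mathcal E(u)}\kappa\ge\int_\R e^{7t}\big[\rho^2-W(\theta,z)\big]\,dt,\qquad\rho:=z+\frac27z'.
\end{equation}

\smallskip

{\it Step 3.} We have $|e^{7t}\eta(z)|\le Mw^2\to0$ as $t\to\pm\infty$. So we may add to the integrand in \eqref{E2} the derivative
$$\frac17\frac d{dt}\big(e^{7t}\eta(z)\big)=e^{7t}\Big(\eta+\frac12\eta'\,(\rho-z)\Big).$$
Since $\rho^2+\frac12\eta'\rho\ge-\frac1{16}(\eta')^2$, the new integrand is at least $e^{7t}(J(z)-W(\theta,z))\ge0$.
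\end{proof}

It remains to solve \eqref{HJ} on the two intervals. We take
\begin{align*}
k&=1.44+1.35\pi_1-0.25\pi_2-0.75\pi_3,&C_0&=25/144,&&\text{if }I=[0,c],\\
k&=1.62-\pi_1=0.62+1.75q,&C_0&=0.1962,&&\text{if }I=[c,1].
\end{align*}
The two sums in the definition of admissibility are less than $12.24$ and $0.1736$ in the first case, and less than $12.23$ and $0.1962$ in the second. So both pairs are admissible. The first polynomial is
$$k=1.79+4.95q-\tfrac{231}{16}q^2+\tfrac{2145}{256}q^3.$$
On $[0,0.53]$ it is concave and lies between $1.6$ and $2.28$.

We estimate $W$ through the inequality
\begin{equation}\label{dual}
W(\theta,z)\le\Psi(\theta,\lambda)+\lambda z,\qquad\Psi(\theta,\lambda):=D(\theta)-\lambda Z(\theta)+\frac{\lambda^2}4C(\theta).
\end{equation}
It holds for all $\lambda$, with equality for $\lambda=2(Z-z)/C$. For $\theta$ near $c$ we use the following lemma, also proved in Section \ref{tech}.

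\begin{lem}\label{edge}
Let $\theta\in I\cap[0.48,0.58]$. Then $D(\theta)\le0$, and
$$W(\theta,z)\le W_0(z):=-0.06z^2+2.35z^3\qquad\text{for }0\le z\le0.026.$$
\end{lem}

In both cases we start with
\begin{equation}\label{eta0}
\eta=0\ \text{ for }z\le0,\qquad\eta=0.489z^2-2.85z^3\ \text{ for }0\le z\le0.026.
\end{equation}
On $[0,0.026]$ we have
$$J-W_0\ge z^2(0.0002+0.1202z-4.569z^2)\ge0.$$

\begin{lem}\label{start}
Let $L$ be a maximum of affine functions with slopes at least $0.002$, and let $L(0.026)\le0$. Assume that $W(\theta,\cdot)\le L$ for all $\theta\in I\setminus[0.48,0.58]$. Then \eqref{HJ} holds for $z\le0.026$, and at every $z$ at which $J(z)\ge\max(L(z),0)$.
\end{lem}

\begin{proof}
On $[0,0.026]$ we have $W_0'<0.002$, and $W_0(0.026)>0$. So $L\le W_0\le J$ there, and $L\le0=J$ for $z\le0$. For the remaining $\theta$ we use Lemma \ref{edge}. It gives $W\le J$ on $[0,0.026]$, and $W\le D\le0$ for all $z$.
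\end{proof}

\section{The case $u\le U$}

In this section we solve \eqref{HJ} for $I=[0,c]$.

\smallskip

{\it Step 1: an explicit majorant.} For $\theta\le0.48$ let
$$\bar D(\theta)=\int_\theta^{0.5285}(\omega-\bar g^2)\,d\mu,\qquad\bar Z(\theta)=\int_\theta^{0.5285}\bar gk\,d\mu,\qquad\bar\Psi=\bar D-\lambda\bar Z+\frac{\lambda^2}4C.$$
By \eqref{low} we have $g\ge\bar g>0$ up to $0.5285$, and $g^2\ge\omega$ on $(0.5285,c)$. Hence $\Psi\le\bar\Psi$ for $\lambda\ge0$.

We claim that, for $\lambda\ge0$, the maximum of $\bar\Psi(\cdot,\lambda)$ on any subinterval of $[0,0.48]$ is attained at an endpoint. Indeed, $\p_\theta\bar\Psi$ has the sign of
$$f=\bar g+\frac\lambda2k-\sqrt\omega.$$
The function $\sqrt\omega$ is convex for $q<5/8$, and $k$ is concave. To see that $\bar g$ is concave, put $\zeta=(0.53-q)/0.47$ and
$$P(\zeta)=0.145\zeta^2-0.065\zeta^3+0.04\zeta^4.$$
Then $\bar g$ is a positive multiple of
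$$(1+\zeta)^{1/2}+0.0015\,\zeta(1+\zeta)^{-1/2}-P(\zeta)(1+\zeta)^{-1/2}.$$
Each of the three terms is concave, the last because $P\ge0$ and
$$(1+\zeta)P''-P'=0.29-0.39\zeta+0.285\zeta^2+0.32\zeta^3>0.$$
So $f$ is concave. It is positive at $q=0.505$, where $\bar g^2/\omega>1.0008$. Therefore on $(0,0.505)$ it can only change sign from negative to positive, and the claim follows.

\smallskip

{\it Step 2: affine bounds for $W$.} The integrals $\bar D$, $\bar Z$, $C$ are elementary. Apart from $\int dm$, their integrands are polynomials times integer powers of $\sqrt{1-q}$. Their values are bounded as follows.
$$\begin{array}{c|l|r|c|c|l|r}
i&\ \theta_i&10^6\bar D\le&\bar Z\ge&C\le&\ \ \lambda_i&10^6b_i\\ \hline
0&0.48&-4&0.02894&0.591&&\\
1&0.455&38&0.04480&0.563&0.0026&77\\
2&0.43&155&0.06114&0.534&0.007&266\\
3&0.38&740&0.09467&0.473&0.0173&862\\
4&0.33&1999&0.12826&0.410&0.037&2600\\
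5&0.28&4150&0.16050&0.349&0.065&5900\\
6&0.23&7370&0.18995&0.293&0.104&11590\\
7&0.18&11760&0.21522&0.246&0.162&21470\\
8&0.13&17302&0.23510&0.210&0.25&38190\\
9&0&32900&0.25680&25/144&0.58&101300
\end{array}$$
The last two columns are chosen so that rows $i-1$ and $i$ give
$$\bar\Psi(\theta_{i-1},\lambda_i)\le-b_i,\qquad\bar\Psi(\theta_i,\lambda_i)\le-b_i.$$
By Step 1 and \eqref{dual},
\begin{equation}\label{lines}
W(\theta,z)\le L_i(z):=\lambda_iz-b_i\qquad\text{for all }z,\text{ if $\theta$ lies between $\theta_{i-1}$ and $\theta_i$}.
\end{equation}
Let $L=\max_iL_i$.

\smallskip

{\it Step 3: $z\le0.2$.} We continue \eqref{eta0} as a $C^1$ function whose derivative is affine between the following nodes. The second column defines $\eta$. The others are computed from it and rounded to one decimal.
$$\begin{array}{l|l|r|r|r}
\ \ z&\quad\eta'&10^6\eta&10^6J&10^6L\\ \hline
0.026&\phantom{-}0.0196482&280.5&0.9&-9.4\\
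0.043&\phantom{-}0.0279&684.6&36.1&35.0\\
0.058&\phantom{-}0.032&1133.9&141.9&141.4\\
0.088&\phantom{-}0.0308&2075.9&661.4&660.4\\
0.118&\phantom{-}0.017&2792.9&1771.8&1770.0\\
0.146&-0.0097&2895.1&3597.3&3594.0\\
0.17&-0.0474&2209.9&6098.5&6090.0\\
0.19&-0.096&775.9&9319.9&9310.0\\
0.2&-0.171&-559.1&14713.3&14700.0
\end{array}$$
Where $\eta$ is quadratic, $J''=-(\eta'')^2/8\le0$. The function $\max(L,0)$ is convex and lies below $J$ at the nodes, hence on all of $[0.026,0.2]$. By Lemma \ref{start}, \eqref{HJ} holds for $z\le0.2$.

\smallskip

{\it Step 4: $0.2\le z\le0.2567$.} Let $z^*=\frac{144}{119}\cdot0.2567=0.3106\ldots$ On $[0.2,z^*]$ we set
$$\eta=\eta_1-4.8\,(z-0.1812)^2,$$
where $\eta_1=0.0011373\ldots$ is determined by continuity at $0.2$. Then
\begin{equation}\label{J1}
J=\eta_1+0.1812^2-5.76\,(z-0.2567)^2\ge F_0(\lambda)+\lambda z\qquad\text{for }\lambda=11.52\,(0.2567-z),
\end{equation}
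where
$$F_0(\lambda):=0.03397-0.2567\lambda+\frac{25}{576}\lambda^2.$$
We have
$$J(0.2)>0.0154>L(0.2),\qquad J(0.21)>0.0214>L(0.21)=0.0205,$$
$$J(0.2567)>0.0339>\max_{i\le8}L_i(0.2567).$$
By the concavity of $J$, Lemma \ref{edge} and \eqref{lines}, this settles the case $z\le0.21$ and the case $\theta\ge0.13$.

If $z\ge0.21$ and $\theta\le0.13$, the number $\lambda$ in \eqref{J1} lies in $[0,0.54]$. For these $\lambda$, rows 8 and 9 of the first table give $\bar\Psi(0.13,\lambda)\le F_0(\lambda)$ and $\bar\Psi(0,\lambda)\le F_0(\lambda)$. We conclude by Step 1 and \eqref{dual}.

\smallskip

{\it Step 5: $z\ge0.2567$.} We now use $\lambda\le0$, and write
$$\Psi(\theta,\lambda)=\int_\theta^c\Big[\omega-\Big(g+\frac\lambda2k\Big)^2\Big]d\mu+\frac{\lambda^2}4C(c).$$
On $(0,0.5285)$ the square is at least $(\bar g+\frac\lambda2k)_+^2$, which in turn is at most $\bar g^2$. The function $(\bar g^2-\omega)_+$ vanishes on $(0,0.49)$, and its integral over $(0.49,0.5285)$ is less than $2\cdot10^{-5}$. Hence, for all $\theta\in I$ and $\lambda\le0$,
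$$\Psi(\theta,\lambda)\le F(\lambda):=m((0,0.53))+2\cdot10^{-5}-\int_0^{0.5285}\Big(\bar g+\frac\lambda2k\Big)_+^2d\mu+\frac{\lambda^2}4C(0.53).$$
Since $\bar g\ge0.97$, the positive part can be dropped when $\lambda\ge-0.8$. We have
$$m((0.5285,0.53))<0.00052,\qquad\bar Z(0)<0.2569,\qquad\int_{0.5285}^{0.53}k^2\,d\mu<0.00142.$$
Together with row 9 this gives
\begin{equation}\label{FF}
F(\lambda)\le0.0335+0.2569|\lambda|+\frac{0.1751}4\lambda^2\le F_0(\lambda)\qquad\text{for }-0.8\le\lambda\le0.
\end{equation}
For $0.2567\le z\le z^*$ the number $\lambda$ in \eqref{J1} is in this range, and \eqref{HJ} follows.

For $z\ge z^*$ we set $\eta=S-2z^2$, where $S=\eta(z^*)+2(z^*)^2$. Then $J=S-z^2$, and
$$S=\eta_1+0.1812^2+0.2567z^*\ge\max_z\big(F_0(-2z)-z^2\big).$$
By \eqref{dual} with $\lambda=-2z$, it suffices to show that $F(-2z)-z^2\le S$. For $z\le0.4$ this follows from \eqref{FF}. The function $F(-2z)-z^2$ is concave, because $C(0.53)<0.65$. Its derivative at $z=0.4$ is at most $2\cdot0.2569-0.8\,(1-0.1751)<0$. So the inequality persists for $z\ge0.4$, and \eqref{HJ} is proved for $I=[0,c]$.

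\section{The case $u\ge U$}

We now solve \eqref{HJ} for $I=[c,1]$, along the same lines.

\smallskip

{\it Step 1.} For $\theta\ge0.58$ let
$$\bar D(\theta)=\int_{0.53}^\theta(\bar g^2-\omega)\,d\mu,\qquad\bar Z(\theta)=\int_{0.53}^\theta\bar gk\,d\mu,\qquad\bar\Psi=\bar D-\lambda\bar Z+\frac{\lambda^2}4C.$$
Let $0\le\lambda\le0.2$. Then $2g\ge1\ge\lambda k$, so $g^2-\lambda gk\le\bar g^2-\lambda\bar gk$ on $(0.53,1)$ by \eqref{up}. Also $g^2\le\omega$ on $(c,0.53)$. Hence $\Psi\le\bar\Psi$.

The derivative $\p_\theta\bar\Psi$ has the sign of $\bar g-\frac\lambda2k-\sqrt\omega$. This function is convex on $[0.53,1)$. Indeed, $k$ is affine, and
$$(\sqrt\omega)''=\frac{(5-8q)\sqrt\omega}{16q^2(1-q)^2}$$
is negative for $q>5/8$ and less than $1<\bar g''$ on $[0.53,5/8]$. The function is also negative at $q=0.55$, where $\bar g^2<\omega$. So the maximum of $\bar\Psi(\cdot,\lambda)$ on any subinterval of $[0.58,1]$ is attained at an endpoint.

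\smallskip

{\it Step 2.} The table is now
$$\begin{array}{c|l|r|c|c|l|r}
i&\ \theta_i&10^6\bar D\le&\bar Z\ge&C\le&\ \ \lambda_i&10^6b_i\\ \hline
0&0.58&3&0.0278&0.416&&\\
1&0.63&160&0.0566&0.470&0.0055&146\\
2&0.68&660&0.0860&0.530&0.017&760\\
3&0.73&1650&0.1157&0.595&0.034&2110\\
4&0.83&5430&0.1732&0.739&0.069&5620\\
5&1&15310&0.2421&0.941&0.16&17400
\end{array}$$
As before it gives \eqref{lines}, and we set $L=\max_iL_i$.

\smallskip

{\it Step 3: $z\le0.13$.} We continue \eqref{eta0} with $\eta'$ affine between the nodes
$$\begin{array}{l|l|r|r|r}
\ \ z&\quad\eta'&10^6\eta&10^6J&10^6L\\ \hline
0.026&\phantom{-}0.0196482&280.5&0.9&-3.0\\
0.053&\phantom{-}0.027&910.2&149.2&145.5\\
0.08&\phantom{-}0.0235&1592.0&617.5&610.0\\
0.1&\phantom{-}0.013&1957.0&1296.4&1290.0\\
0.13&-0.026&1762.0&3409.7&3400.0
\end{array}$$
The concavity of $J$ between the nodes and Lemma \ref{start} give \eqref{HJ} for $z\le0.13$.

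\smallskip

{\it Step 4: $z\ge0.13$.} We set $\eta=\eta_1-2(z-0.121)^2$, where $\eta_1=0.001923\ldots$ is determined by continuity. Then
$$J=\eta_1+0.121^2-(z-0.242)^2\ge F_0(\lambda)+\lambda z\qquad\text{for }\lambda=2(0.242-z),$$
where now $F_0(\lambda):=0.0165-0.242\lambda+\lambda^2/4$. We have
$$J(0.13)>0.004>L(0.13),\qquad J(0.162)>0.01>L(0.162),$$
$$J(0.242)>0.0165>\max_{i\le4}L_i(0.242).$$
This settles the case $z\le0.162$, and the case $z\le0.242$, $\theta\le0.83$.

If $0.162\le z\le0.242$, then $\lambda\in[0,0.16]$. Rows 4 and 5 give $\bar\Psi(\theta,\lambda)\le F_0(\lambda)$ for $\theta=0.83$ and $\theta=1$. By Step 1 the same holds for all $\theta\ge0.83$.

Finally let $z\ge0.242$, so that $\lambda\le0$. The integral of $(\omega-\bar g^2)_+$ over $(0.53,1)$ is less than $2\cdot10^{-5}$, and $\bar Z(1)<0.2422$. The interval $(c,0.53)$ contributes at most $0$ to $D$ and less than $0.001$ to $Z$. Hence, for all $\theta\in I$,
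$$\Psi(\theta,\lambda)\le0.0154+0.2432|\lambda|+\frac{0.941}4\lambda^2\le F_0(\lambda).$$
This proves \eqref{HJ} for $I=[c,1]$.

\smallskip

Theorem \ref{min} now follows from Lemma \ref{sym} and Proposition \ref{crit}.

\section{Proof of some technical lemmas}\label{tech}

\begin{proof}[Proof of Proposition \ref{cone}]
As for the axially symmetric cones in \cite{FR}, the aperture has to be chosen so that the positive harmonic function in the slit domain has degree $1/2$. We do this by separation of variables. Throughout, $d=1-c$.

\smallskip

{\it Step 1: separation of variables.} Introduce the sphero-conal coordinates $q_1\in[0,c]$, $q_2\in[c,1]$ by
$$\frac{|x''|^2}{r^2}=\frac{q_1q_2}c,\qquad\frac{|x'|^2}{r^2}=\frac{(1-q_1)(1-q_2)}d,\qquad\frac{y^2}{r^2}=\frac{(c-q_1)(q_2-c)}{cd}.$$
On $\{y=0\}$ we have $(q_1,q_2)=(q,c)$ if $q\le c$, and $(q_1,q_2)=(c,q)$ if $q\ge c$. On functions of $q_1,q_2$ the Laplacian of $S^7$ is $4(\mathcal L_{q_1}-\mathcal L_{q_2})/(q_2-q_1)$, where
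$$\mathcal L_q=q(1-q)(c-q)\Big[\p_q^2+\Big(\frac3{2q}+\frac2{q-1}+\frac1{2(q-c)}\Big)\p_q\Big].$$
So $r^{1/2}f_1(q_1)f_2(q_2)$ is harmonic if both $f_i$ solve $\mathcal Lf=(\frac{13}{16}q+h)f$ with the same constant $h$. We write
$$f_1=\frac{(c-q)^{1/2}}{1-q}H(q),\qquad f_2=q^{-1/2}N(1-q),$$
$$h=\frac{3c}2(1-a)-\frac34,\qquad b=\frac{17}{16}+\frac c2-\frac32ca,$$
where $a$ is a new parameter. The equations become
\begin{align}
q(1-q)(c-q)H''+\tfrac32(1-q)(c-2q)H'+\big(\tfrac32ca-\tfrac{33}{16}q\big)H&=0,\label{H}\\
p(1-p)(d-p)N''+\big(2d-\tfrac52(1+d)p+3p^2\big)N'+\big(b-\tfrac{33}{16}p\big)N&=0.\label{N}
\end{align}

\smallskip

{\it Step 2: the choice of $c$ and $a$.} The power series
\begin{align*}
H&=1-aq\,(1+\rho_2q+\rho_2\rho_3q^2+\dots),\\
N&=1-\frac b{2d}\,p\,(1+\rho_2'p+\rho_2'\rho_3'p^2+\dots)
\end{align*}
solve \eqref{H} and \eqref{N} provided that, for $j\ge2$,
\begin{align*}
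\rho_j&=\frac{j^2-49/16}{j^2+2j+c\,[\,j^2+\frac j2-\frac32a-(j+1)(j+\frac32)\rho_{j+1}]},\\
\rho_j'&=\frac{j^2-49/16}{j(j+\frac32)(1+d)-b-d(j+1)(j+2)\rho_{j+1}'},
\end{align*}
and that the following two quantities vanish:
$$G_1=a\Big(3+c\big(\tfrac32-\tfrac32a-5\rho_2\big)\Big)-\tfrac{33}{16},\qquad G_2=b\Big(\tfrac52(1+d)-b-6d\rho_2'\Big)-\tfrac{33}8d.$$

Let $(c,a)$ vary in the rectangle $[0.5285,0.53]\times[0.7069,0.7073]$. The maps $\rho_{j+1}\mapsto\rho_j$ and $\rho_{j+1}'\mapsto\rho_j'$ are increasing and send $[0,1]$ into $(0,1)$. For large $j$ their Lipschitz constants are less than $0.6$. So the recursions have unique solutions in $(0,1)$, which depend continuously on $(c,a)$. Starting from $\rho_{10},\rho_{10}'\in[0,1]$, eight steps give
$$0.1192\le\rho_2\le0.1194,\qquad0.1326\le\rho_2'\le0.1330$$
throughout the rectangle. With these bounds we find
\begin{align*}
G_1&<-10^{-4}\ \text{ if }a=0.7069,&G_1&>10^{-4}\ \text{ if }a=0.7073,\\
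G_2&<-10^{-4}\ \text{ if }c=0.5285,&G_2&>10^{-4}\ \text{ if }c=0.53.
\end{align*}
By the Poincar\'e--Miranda theorem, $G_1$ and $G_2$ have a common zero in the rectangle, which we fix.

The two series converge in the unit disc, and all their coefficients except the first are negative. Comparison with geometric series gives $H>1/2$ on $[0,c]$ and $N>1/2$ on $[0,d]$. We also record that
$$\beta:=\tfrac{33}{16}-\tfrac32a\in[1.00155,\,1.00215].$$

\smallskip

{\it Step 3: proof of} (i) {\it and} (ii). Define
\begin{equation}\label{U}
U=\frac{r^{1/2}(c-q_1)^{1/2}}{\sqrt\pi\,(cd)^{1/4}}\cdot\frac{d\,H(q_1)}{(1-q_1)H(c)}\cdot\frac{c^{1/2}N(1-q_2)}{q_2^{1/2}N(d)}.
\end{equation}
The last two factors are analytic and positive, and equal $1$ at $q_i=c$. The $q_i$ are the roots of a quadratic polynomial with coefficients that are smooth away from the origin. They coincide only on the cone $\p_{\R^7}\mathcal P$, and $\{q_1=c\}=\mathcal P$. So $U$ is smooth, positive and harmonic outside $\mathcal P$. On $S^7$ we have
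$$|\nabla q_i|^2=\frac{4q_i(1-q_i)|c-q_i|}{q_2-q_1},\qquad\operatorname{dist}(X,F(U))\le M(q_2-q_1).$$
This gives the gradient bound, and then $U\in H^1_{loc}$. The statements on the size of $U$ in (ii) follow from \eqref{U}.

For the monotonicity, let $X\mapsto X^*$ be the reflection in the boundary of a half-space $\{x'\cdot e>\delta\}$, with $\delta>0$. If $X$ is in this half-space and in $\mathcal P$, then $X^*\in\mathcal P$. Hence $(U(X^*)-U(X))_+$ is harmonic where it is positive, so it is subharmonic in the half-space. It vanishes on the boundary and is $O(r^{1/2})$. By the Phragm\'en--Lindel\"of principle it is zero, so $U$ is nondecreasing in $|x'|$. The argument for $x''$ is the same, with the roles of $X$ and $X^*$ exchanged.

\smallskip

{\it Step 4: the function $g$ on $(0,c)$.} Let
$$\zeta=\frac{c-q}d,\qquad\tilde H(\zeta)=\frac{H(c-d\zeta)}{H(c)}.$$
Abel's inversion formula applied to \eqref{U} gives $2U=T(g\chi_{(0,c)})$, with
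\begin{equation}\label{g1}
g=\frac{(1-q)^{1/2}}{(cd)^{1/4}}\,\frac{Q(\zeta)}{1+\zeta},\qquad Q(\zeta)=\frac2\pi\int_0^1(\zeta\tilde H)'(s\zeta)\,\frac{s^{1/2}}{(1-s)^{1/2}}\,ds.
\end{equation}
The map $\tilde H\mapsto Q$ multiplies $\zeta^j$ by $1,\frac32,\frac{15}8,\frac{35}{16},\frac{315}{128}$ for $j=0,\dots,4$.

By \eqref{H}, the Taylor coefficients $e_j$ of $\tilde H$ at $0$ satisfy $e_{-1}=0$, $e_0=1$ and
$$(j+1)\big(j+\tfrac32\big)e_{j+1}=\Big[\beta+\tfrac32j(2\varrho-1)-j(j-1)(1-\varrho)\Big]e_j+\varrho\big(j^2-\tfrac{49}{16}\big)e_{j-1},$$
where $\varrho=d/c\in[0.8867,0.8922]$. This gives
$$e_1\ge0.6677,\qquad e_2\ge-0.0772,\qquad e_3\ge0.03,\qquad e_4\ge-0.01625.$$
Since $H^{(5)}\le0$ on $[0,c]$, we have $\tilde H^{(5)}\ge0$. So $\tilde H$ and $\tilde H'$ lie above their Taylor polynomials of degrees four and three. By \eqref{g1} we obtain $Q\ge Q_0$.

With $P$ as in Section 4,
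$$\frac{Q_0(\zeta)}{1+\zeta}=1+\frac{0.0015\,\zeta}{1+\zeta}-\frac{P(\zeta)}{1+\zeta},$$
and $P/(1+\zeta)$ is increasing. Replacing $\zeta$ by the larger number $(0.53-q)/0.47$ therefore raises this expression by at most $5\cdot10^{-6}$. Since $(cd)^{-1/4}\ge1.41536$ and $0.6652/0.47<1.41532$, we get $g\ge\bar g$ on $(0,0.5285]$.

For $0.48\le q<c$ we have $\xi\le0.05$, and
$$\frac g{\sqrt\omega}=\frac{Q(\zeta)}{1+\zeta}\Big(1+\frac{(2c-1)\xi-\xi^2}{cd}\Big)^{1/4}\ge(1+0.0031\xi-0.664\xi^2)(1+0.0571\xi-1.01\xi^2).$$
The product is at least $1+0.06\xi-1.7\xi^2$. This proves \eqref{low}, and also $g\ge1/2$ on $(0,c)$.

\smallskip

{\it Step 5: the function $g$ on $(c,1)$.} By \eqref{U}, $\sigma=0$ on $(0,c)$, and
$$\sigma(q)=\frac{(cd)^{1/4}}{\sqrt\pi}\Big(\frac c{q(q-c)}\Big)^{1/2}\frac{N(1-q)}{N(d)}\qquad\text{for }q>c.$$
Hence $T^*\sigma=g\chi_{(c,1)}$, with
$$g=\Big(\frac dc\Big)^{1/4}\frac cq\cdot\frac1\pi\int_0^1\frac{N(d-s\xi)}{N(d)}\,\frac{ds}{\sqrt{s(1-s)}}.$$
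The function $N$ is decreasing and concave. Evaluating \eqref{N} at $p=d$ gives
$$-\frac{N'(d)}{N(d)}=2\nu,\qquad\nu:=\frac{1-c/2-c\beta}{cd}.$$
So the average in the formula for $g$ lies between $1$ and $1+\nu\xi$. In particular $g\ge1/2$. Using only $\beta\ge1$ we obtain
$$g\le\Big(\frac dc\Big)^{1/4}\frac{2-3c+c^2/q}{2d}.$$
The right side and $\bar g$ are affine in $1/q$, so it suffices to compare them at $q=0.53$ and $q=1$. There the right side is at most $0.97045$ and $0.7151$ respectively, which is less than $\bar g$.

Finally,
$$\frac g{\sqrt\omega}\le(1+\nu\xi)\Big(1+\frac\xi c\Big)^{-3/4}\Big(1-\frac\xi d\Big)^{-1/4}.$$
At $\xi=0$ the logarithm of the right side vanishes, and its derivative is
$$-\frac{2c-1}{4cd}-\frac{\beta-1}d\le-0.0603.$$
Its second derivative is at most $3.14$ for $\xi\le0.0515$. This gives \eqref{up}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{sym}]
If $U$ is not a minimizer, then after scaling there is $u_0$ with $u_0=U$ outside $B_1$ and $\mathcal E(u_0)<0$. We may assume that $u_0\ge0$. Reflecting the half with less energy, we may assume that $u_0$ is even. Choose $\varepsilon,K>0$ with $\varepsilon|y|\le U\le K$ in $B_1$. Truncating $u_0$ from above by $K$ and from below by $\varepsilon|y|$ in $B_1$ does not increase the energy. Hence we may assume that $U_-\le u_0\le U_+$, where
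$$U_+=\max\big(U,\,K\chi_{\{|x''|<1,\ |y|<1\}}\big),\qquad U_-=\begin{cases}\min(U,\varepsilon|y|)&\text{if }|x'|<1,\ |y|<1,\\U&\text{otherwise.}\end{cases}$$
By Proposition \ref{cone}(ii), both $U_\pm$ are nondecreasing in $|x'|$, nonincreasing in $|x''|$, and equal to $U$ outside a bounded set.

Minimize $\mathcal E$ among the even functions between $U_-$ and $U_+$. The minimum is negative, and the minimizers form a nonempty set which is compact in $L^2_{loc}$. Among them choose $u$ so as to minimize
\begin{equation}\label{mom}
\int(u-U)\big(|x''|^2-|x'|^2\big)\,dX.
\end{equation}
Let $X\mapsto X^*$ be the reflection in the boundary of a half-space $\{x''\cdot e<\delta\}$ or $\{x'\cdot e>\delta\}$, with $\delta>0$. The polarization of $u$ equals $\max(u(X),u(X^*))$ in the half-space and $\min(u(X),u(X^*))$ outside it. Polarization preserves order and leaves $U$ and $U_\pm$ unchanged, so it preserves our class. It also preserves $\mathcal E$, and it strictly decreases \eqref{mom} unless it leaves $u$ unchanged.

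Thus $u$, and with it its trace, is invariant under all these polarizations. This means that the trace is radially nondecreasing in $x'$ and radially nonincreasing in $x''$ (see \cite{BS}). So $\min(u,U)$ and $\max(u,U)$ are monotone competitors. Since
$$\mathcal E(\min(u,U))+\mathcal E(\max(u,U))=\mathcal E(u)<0,$$
one of them has the required properties.
\end{proof}

\begin{proof}[Proof of Lemma \ref{symbol}]
The zeros and poles of a partial product in \eqref{R} interlace. So the partial product equals
$$1+s\sum_l\frac{w_l}{(2l+4)^2+s},\qquad\text{with }w_l>0.$$
By the Cauchy--Schwarz inequality,
$$\Big(\sum_l\frac{w_l}{(2l+4)^2+s}\Big)^{-1}=\min\Big\{\sum_l\frac{(2l+4)^2+s}{w_l}\,t_l^2:\ \sum_lt_l=1\Big\},$$
which is concave in $s$. In the limit we find that $s/R_j(s)$ is concave, so it lies below its tangent line at $s=16$. We have
$$1+R_0(\tau^2)=\frac{4+\tau^2}{1+\tau^2}\cdot\frac{\pi\tau}8\coth\frac{\pi\tau}2,$$
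and the other $R_j$ follow from \eqref{R}. The values at $s=16$ are
$$\begin{array}{c|c|c|c}
j&R_j&R_j'&\text{tangent line}\\ \hline
0&0.848009&0.0414392&14.752+0.25723\,s\\
1&0.330566&0.0181938&42.623+0.36116\,s\\
2&0.171908&0.0099779&86.435+0.41489\,s\\
3&0.104298&0.0062168&146.30+0.44393\,s
\end{array}$$
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{edge}]
Let $\hat g=\hat G\sqrt\omega$ be the second bound for $g$ in \eqref{low}, respectively \eqref{up}. Let $\hat D$, $\hat Z$, $\hat W$ be defined with $\hat g$ in place of $g$, and set $\xi_0=|\theta-c|$. The integrand of $\hat D$, with respect to $d\xi$, is $\pm(1-\hat G^2)q^{1/2}(1-q)$. That of $\hat Z$ is $\hat Gk\,(q(1-q))^{3/4}$. We claim that
\begin{equation}\label{claim}
\hat D\le0,\qquad0\le\hat Z\le0.031,\qquad\hat D\le\varphi(\hat Z),\quad\text{where }\varphi(s):=-0.063s^2+2.35s^3.
\end{equation}

If $\theta\le c$, then $\xi\le\xi_0\le0.05$, and
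\begin{gather*}
1-\hat G^2\le-0.12\xi+3.4\xi^2,\qquad0.342\le q^{1/2}(1-q)\le0.343+0.41\xi,\\
0.565+1.1\xi\le\hat Gk\,(q(1-q))^{3/4}\le0.569+1.3\xi.
\end{gather*}
Integrating, we get
\begin{gather*}
\hat D\le-0.0205\xi_0^2+0.389\xi_0^3+0.35\xi_0^4\le0,\\
0.565\xi_0+0.55\xi_0^2\le\hat Z\le0.569\xi_0+0.65\xi_0^2.
\end{gather*}
Hence $\varphi(\hat Z)-\hat D\ge\xi_0^2\,(0.0001-0.0132\xi_0+0.88\xi_0^2)\ge0$.

If $\theta\ge c$, then $\xi\le\xi_0\le0.0515$, and
\begin{gather*}
\hat G^2-1\le-0.12\xi+3.21\xi^2,\qquad0.342-0.45\xi\le q^{1/2}(1-q)\le0.3428,\\
0.544\le\hat Gk\,(q(1-q))^{3/4}\le0.546+0.5\xi.
\end{gather*}
Therefore
$$\hat D\le-0.0205\xi_0^2+0.385\xi_0^3\le0,\qquad0.544\xi_0\le\hat Z\le0.559\xi_0.$$
Hence $\varphi(\hat Z)-\hat D\ge\xi_0^2\,(0.0008-0.007\xi_0)\ge0$, and \eqref{claim} is proved. In particular $D\le\hat D\le0$.

In both cases $0.36\le C(\theta)\le0.65$. Let $0\le z\le0.026$ and $\lambda=2(\hat Z-z)/C$, so that $|\lambda|\le0.18$. For such $\lambda$, replacing $g$ by $\hat g$ increases $\Psi$, because $g^2\pm\lambda gk$ is increasing in $g\ge1/2$. By \eqref{dual} we obtain $W(\theta,z)\le\hat W(\theta,z)$. Finally, $|\varphi'(s)|\le0.126s$ on $[0,0.031]$. With $\delta=|\hat Z-z|$ this gives
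$$\hat W\le\varphi(z)+0.126(z+\delta)\delta-\frac{\delta^2}{0.65}\le\varphi(z)+0.003z^2=W_0(z).\qedhere$$
\end{proof}

\begin{thebibliography}{EKPSS}

\bibitem[BS]{BS} F. Brock, A. Yu. Solynin, {\it An approach to symmetrization via polarization}, Trans. Amer. Math. Soc. 352 (2000), 1759--1796.

\bibitem[CJK]{CJK} L. Caffarelli, D. Jerison, C. Kenig, {\it Global energy minimizers for free boundary problems and full regularity in three dimensions}, Contemp. Math. 350 (2004), 83--97.

\bibitem[CRS]{CRS} L. Caffarelli, J.-M. Roquejoffre, Y. Sire, {\it Variational problems with free boundaries for the fractional Laplacian}, J. Eur. Math. Soc. 12 (2010), 1151--1179.

\bibitem[DJ]{DJ} D. De Silva, D. Jerison, {\it A singular energy minimizing free boundary}, J. Reine Angew. Math. 635 (2009), 1--21.

\bibitem[DR]{DR} D. De Silva, J.-M. Roquejoffre, {\it Regularity in a one-phase free boundary problem for the fractional Laplacian}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 29 (2012), 335--367.

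\bibitem[DS1]{DS1} D. De Silva, O. Savin, {\it Regularity of Lipschitz free boundaries for the thin one-phase problem}, J. Eur. Math. Soc. 17 (2015), 1293--1326.

\bibitem[DS2]{DS2} D. De Silva, O. Savin, {\it $C^\infty$ regularity of certain thin free boundaries}, Indiana Univ. Math. J. 64 (2015), 1575--1608.

\bibitem[DS3]{DS3} D. De Silva, O. Savin, {\it Boundary Harnack estimates in slit domains and applications to thin free boundary problems}, Rev. Mat. Iberoam. 32 (2016), 891--912.

\bibitem[EKPSS]{EKPSS} M. Engelstein, A. Kauranen, M. Prats, G. Sakellaris, Y. Sire, {\it Minimizers for the thin one-phase free boundary problem}, Comm. Pure Appl. Math. 74 (2021), 1971--2022.

\bibitem[FR]{FR} X. Fern\'andez-Real, X. Ros-Oton, {\it Stable cones in the thin one-phase problem}, arXiv:2009.11626.

\bibitem[FTW1]{FTW1} B. Firester, R. Tsiamis, Y. Wang, {\it Stability inequalities for one-phase cones}, arXiv:2601.16966.

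\bibitem[FTW2]{FTW2} B. Firester, R. Tsiamis, Y. Wang, {\it Area-minimizing capillary cones}, arXiv:2601.18794.

\bibitem[He]{He} I. Herbst, {\it Spectral theory of the operator $(p^2+m^2)^{1/2}-Ze^2/r$}, Comm. Math. Phys. 53 (1977), 285--294.

\bibitem[Ho]{Ho} G. Hong, {\it The singular homogeneous solutions to one phase free boundary problem}, Proc. Amer. Math. Soc. 143 (2015), 4009--4015.

\bibitem[JK]{JK} W. J\"ager, H. Kaul, {\it Rotationally symmetric harmonic maps from a ball into a sphere and the regularity problem for weak solutions of elliptic systems}, J. Reine Angew. Math. 343 (1983), 146--161.

\bibitem[JS]{JS} D. Jerison, O. Savin, {\it Some remarks on stability of cones for the one-phase free boundary problem}, Geom. Funct. Anal. 25 (2015), 1240--1257.

\bibitem[L]{L} G. Lawlor, {\it A sufficient criterion for a cone to be area-minimizing}, Mem. Amer. Math. Soc. 91 (1991), no. 446.

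\bibitem[O]{O} OpenAI, {\it The critical dimension for one-phase Bernoulli minimizers}, preprint, September 2026.

\bibitem[S]{S} I. N. Sneddon, {\it Mixed boundary value problems in potential theory}, North-Holland, 1966.

\bibitem[Y]{Y} D. Yafaev, {\it Sharp constants in the Hardy--Rellich inequalities}, J. Funct. Anal. 168 (1999), 121--144.

\end{thebibliography}

\end{document}
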